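\documentclass[12pt, notitlepage]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nonumtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title{Finding Midpoint Configurations in Sparse Sets of Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nontrivial $s$-configuration consists of $s$ distinct integers and all their pairwise averages. We prove that a subset of $[N]$ containing no such configuration has density at most
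\[ 2\exp\bigl(-c\,s^{-\log_2 3}(\log N/\log\log N)^{3/16}\bigr), \]
where $c>0$ is absolute. This improves the bounds of Shao, Beker and Zhi in both $s$ and $N$. The case $s=2$ raises the exponent in Roth's theorem from Raghavan's $1/6$ to $3/16$. We also obtain a larger explicit exponent in the Erd\H{o}s--Moser problem on sumfree subsets.
\end{abstract}

\maketitle

\section{Introduction}

Write $[N]=\{1,\dots,N\}$. Our starting point is the theorem of Roth \cite{roth} on $3$-term arithmetic progressions ($3$-APs).

\begin{nonumtheorem}[Roth]
If $\delta>0$ and $N$ is large in terms of $\delta$, then every subset of $[N]$ of density at least $\delta$ contains a nontrivial $3$-AP.
\end{nonumtheorem}

After a long series of improvements, Kelley and Meka \cite{km} showed that one may take $\delta=\exp(-c(\log N)^{1/12})$. Bloom and Sisask \cite{bs1,bs2} raised the exponent to $1/9$, and Raghavan \cite{raghavan} raised it to $1/6-o(1)$. By Behrend's construction \cite{behrend}, it cannot exceed $1/2$.

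For $s\geq2$, an $s$-configuration is a set of integers of the form
\[ \{(x_i+x_j)/2:1\leq i\leq j\leq s\}. \]
It is nontrivial if $x_1,\dots,x_s$ are distinct, so that a nontrivial $2$-configuration is a nontrivial $3$-AP. Improving on Dousse \cite{dousse}, Shao \cite{shao} found these configurations in all subsets of $[N]$ of density at least $100(\log\log N/\log N)^{1/(6s(s+1))}$. Beker \cite{beker} combined the Kelley--Meka method with the graph counting lemma of Filmus, Hatami, Hosseini and Kelman \cite{fhhk} to prove the first statement below. The second is a refinement due to Zhi \cite{zhi}.

\begin{theorem}[Beker, Zhi]\label{thm:old}
Let $A\subset[N]$ have density $\delta>0$. Put $L=\log(2/\delta)$ and $L'=L+\log 2s$. Then $A$ contains a nontrivial $s$-configuration if $\log N\geq Cs^{68}L^{16}$, or if
\[ \log N\geq C\bigl(s^{36}L^6(L')^6+s^{34}L^8(L')^5+s^{32}L^{14}L'+s^{30}L^{16}\bigr). \]
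\end{theorem}

Here and below $c$ and $C$ denote positive absolute constants. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $s\geq2$ and $N\geq3$, and let $A\subset[N]$ with $|A|=\delta N$. If
\[ \delta\geq 2\exp\left(-\frac{c}{s^{\log_2 3}}\left(\frac{\log N}{\log\log N}\right)^{3/16}\right), \]
then $A$ contains a nontrivial $s$-configuration.
\end{theorem}

In the notation of Theorem \ref{thm:old}, the proof shows that
\[ \log N\geq Cs^{8.46}L^{16/3}\log(2L) \]
is enough. The result is new even for $s=2$, where it says that a subset of $[N]$ without nontrivial $3$-APs has density $O(\exp(-c(\log N/\log\log N)^{3/16}))$.

The theorem does not match the known constructions. Behrend's example shows that $\log N\gg L^2$ is necessary, and random sets \cite{green} show that $\log N\gg s$ is necessary at some fixed density. We have not been able to close the gap in either parameter.

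The proof has two main ideas. The first is to avoid counting graphs. The $2^k$ vertices of a cube
\[ \{y+\omega_1n_1+\dots+\omega_kn_k:\omega_i\in\{-1,0,1\}\} \]
have all their averages in the cube. We find such a cube by applying a local form of Roth's theorem $k$ times, and each application roughly triples $L$. Building cubes one direction at a time is an old device; see Fox and Pham \cite{foxpham} for its use with $3$-APs in vector spaces.

The second idea improves Roth's theorem itself. When $A$ has few $3$-APs, Raghavan finds a density increment on a Bohr set with $O(L^4)$ new frequencies. We treat this Bohr set as provisional. If the density on some translate of it has grown by a factor $e^\lambda$, we keep it. If not, then smoothing $A$ by it gives a function that is bounded by about $e^\lambda$ and is still detectably nonuniform. For that function a second argument finds an increment with only $O(\lambda^2L^2)$ new frequencies, and the provisional ones are discarded. The choice $\lambda=L^{2/3}$ balances the two cases.

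The tools used to carry this out are not new. Sifting and spectral positivity are due to Kelley and Meka, and we follow the treatment in \cite{bs1}. Iterated sifting, and its use in the first increment, are Raghavan's. Almost-periodicity is due to Croot and Sisask \cite{cs} and Sanders \cite{sanders-br}. We need the sharper martingale form of Fei \cite{fei}, together with his use of Bernstein's inequality; see also Hosseini, Kelley and Lovett \cite{hkl}. We prove the versions we need.

Like the earlier results, Theorem \ref{thm:main} has an application to a problem of Erd\H{o}s and Moser.

\begin{corollary}\label{cor:sumfree}
Fix $0<\gamma<3/(16\log_23)=0.118\ldots$, and let $n$ be sufficiently large. Every set $A$ of $n$ integers has a subset $B$ with $|B|\geq(\log n)^{1+\gamma}$ such that $b+b'\notin A$ for all distinct $b,b'\in B$.
\end{corollary}

Sanders \cite{sanders-em} proved this for an unspecified $\gamma>0$. Beker obtained all $\gamma<1/68$, and Zhi all $\gamma<1/36$.

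Section \ref{sec:bohr} fixes notation for Bohr sets, and Section \ref{sec:ap} constructs almost-periods. Section \ref{sec:dich} shows that a set with few $3$-APs has large autocorrelation on a difference set. In Section \ref{sec:incr} we prove the two density increments and deduce Theorem \ref{thm:main}. Corollary \ref{cor:sumfree} is proved in Section \ref{sec:sumfree}.

\section{Bohr Sets: Notation and Standard Facts}\label{sec:bohr}

We work in $G=\Z/M\Z$ with $M$ odd. Convolutions, inner products and norms on $G$ use counting measure, while $\E$ denotes an average or expectation. We write $\mu_S=1_S/|S|$ and $\hat f(\xi)=\sum_xf(x)e(-\xi x/M)$, where $e(\theta)=e^{2\pi i\theta}$. Thus $\langle f,g\rangle=\E_\xi\hat f(\xi)\overline{\hat g(\xi)}$. The $\ell$-fold convolution power of $\tau$ is $\tau^{*\ell}$. All implied constants are absolute, and throughout
\[ \epsilon=1/100. \]

\begin{definition}[Bohr sets]
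For nonempty $\Gamma\subset G$ and $\rho>0$, let $\Lambda=\Lambda_{\Gamma,\rho}$ be the set of $x\in G$ with $\|\xi x/M\|\leq\rho$ for all $\xi\in\Gamma$, where $\|\cdot\|$ is the distance to the nearest integer. Its dimension is $d=|\Gamma|$ and its radius is $\rho$. The dilate $\kappa\Lambda$ is $\Lambda_{\Gamma,\kappa\rho}$. We call $\Lambda$ regular if
\[ 1-100d|\kappa|\leq|(1+\kappa)\Lambda|/|\Lambda|\leq1+100d|\kappa|\qquad\text{for }|\kappa|\leq1/(100d). \]
\end{definition}

Our regular Bohr sets will always have radius at most $1$. The next lemma is in \cite[Section 4.4]{taovu}.

\begin{lemma}[Size and regularity]\label{lem:size}
A Bohr set $\Lambda$ of dimension $d$ and radius $\rho\leq1$ has at least $\rho^dM$ elements, and $\kappa\Lambda$ is regular for some $\kappa\in[1/2,1]$.
\end{lemma}

Since $M$ is odd, $2\cdot\Lambda=\{2x:x\in\Lambda\}$ is the Bohr set $\Lambda_{2^{-1}\Gamma,\rho}$. It is regular if $\Lambda$ is.

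\begin{lemma}[Narrowing]\label{lem:narrow}
Let $\Lambda$ be regular of dimension $d$, and let $0<\eta\leq1$. Put $\kappa=\eta/(100d)$ and $\Lambda^+=(1+\kappa)\Lambda$. Then $|\Lambda+\kappa\Lambda|\leq|\Lambda^+|\leq(1+\eta)|\Lambda|$, and
\[ \mu_\Lambda\leq(1+\eta)\,\mu_{\Lambda^+}*\nu \]
for every probability measure $\nu$ supported on $\kappa\Lambda$.
\end{lemma}

\begin{proof}
We have $\Lambda+\kappa\Lambda\subset\Lambda^+$, so $\mu_{\Lambda^+}*\nu=1/|\Lambda^+|$ on $\Lambda$. Now use regularity.
\end{proof}

In this situation, $\Lambda[\eta]$ denotes a regular dilate $\kappa'\Lambda$ with $\kappa/2\leq\kappa'\leq\kappa$. A sum of $j$ elements of $\Lambda[\eta/j]$ lies in $\kappa\Lambda$.

\section{Almost-Periods from Random Sampling}\label{sec:ap}

Part (i) of the next proposition is a local version of Fei's martingale estimate \cite{fei}. Part (ii) is a local version of Chang's lemma \cite{chang}, proved along the lines of Sanders \cite{sanders-other}.

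\begin{proposition}[Almost-periods, local version]\label{prop:ap}
Let $\Lambda$ be a regular Bohr set of dimension $d$ and radius $\rho$. Let $S\subset G$ be nonempty with $|S+\Lambda|\leq e^t|S|$, where $t\geq1$, and let $m$ be a positive integer. There is a symmetric probability measure $\tau$ on $\Lambda+\Lambda$ with $0\leq\hat\tau\leq1$, and there is a regular Bohr set $\Lambda^*\subset\Lambda$ of dimension $d+O(mt)$ and radius $\gg\rho/(d^2mt)$, with the following properties.
\begin{enumerate}
\item[(i)] Let $\psi:G\to[0,1]$, let $\nu$ be a probability measure, and let $\ell$ be a positive integer. Suppose that for some $q\geq1$,
\[ \|\nu\|_\infty\,|\supp\nu+\supp\tau^{*\ell}|\leq e^q\qquad\text{and}\qquad m\geq10^6q\ell. \]
Then $|\langle\psi,\nu*\mu_S*\tau^{*\ell}\rangle-\langle\psi,\nu*\mu_S\rangle|\leq\epsilon$.
\item[(ii)] If $\hat\tau(\xi)\geq1/2$ and $x\in\Lambda^*$, then $\|\xi x/M\|\leq\epsilon/20$.
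\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\ba\in S^m$ and $z\in\Lambda$ uniformly and independently. Put $\bb=\ba+z$, adding $z$ to every coordinate. Given $\bb$, the element $z$ is uniform on
\[ X_\bb=\{x\in\Lambda:\bb-x\in S^m\}. \]
Let $z'$ be uniform on $X_\bb$ and conditionally independent of $z$, and put $\ba'=\bb-z'$ and $h=z'-z$. Then $\ba'$ is also uniform on $S^m$, and $\ba=\ba'+h$. Let $\tau$ be the law of $h$. It is symmetric, and $\hat\tau=\E|\hat\mu_{X_\bb}|^2$.

\emph{Proof of (i).} Put $F(y)=\E_{a\in S}\psi(y+a)$ and $F_\ba(y)=\frac1m\sum_i\psi(y+a_i)$. Note that $F_\ba(y)=F_{\ba'}(y+h)$. Take independent copies $(\ba_j,\ba_j',h_j)$, $1\leq j\leq\ell$, of $(\ba,\ba',h)$. Choose $y_0$ according to $\nu$, independently of these, and put $y_j=y_{j-1}+h_j$. We must bound $|\E(F(y_\ell)-F(y_0))|$. We have $F(y_\ell)-F(y_0)=Y-Y'$, where
\[ Y=\sum_{j=1}^\ell\bigl(F_{\ba_j}(y_{j-1})-F(y_{j-1})\bigr),\qquad
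Y'=\sum_{j=1}^\ell\bigl(F_{\ba_j'}(y_j)-F(y_j)\bigr). \]

Given $y_0$ and the first $j-1$ triples, the $j$th term of $Y$ is an average of $m$ independent variables of mean zero, each ranging in an interval of length $1$. Hoeffding's lemma gives $\E e^{\theta Y}\leq\exp(\theta^2\ell/(8m))$ for real $\theta$. Hence
\[ \Prob(|Y|>\epsilon/4)\leq p_0:=2\exp(-\epsilon^2m/(8\ell)). \]
For fixed $y\in G$, let $Y'(y)$ be the sum defining $Y'$ when we set $y_\ell=y$ and $y_{j-1}=y_j-h_j$. Exposing the triples in reverse order gives $\Prob(|Y'(y)|>\epsilon/4)\leq p_0$ in the same way. Therefore
\[ \Prob(|Y'|>\epsilon/4)=\sum_y\E\bigl[\nu(y-h_1-\dots-h_\ell)1_{|Y'(y)|>\epsilon/4}\bigr]\leq e^qp_0, \]
since only $y\in\supp\nu+\supp\tau^{*\ell}$ contribute. As $0\leq F\leq1$, the quantity to be bounded is at most $\epsilon/2+2e^qp_0\leq\epsilon$.

\emph{Proof of (ii).} Put $n=\lceil50mt\rceil$ and $\Lambda'=\Lambda[1/n]$. By Lemma \ref{lem:narrow} we have $\mu_\Lambda\leq2\beta$, where $\beta=\mu_{\Lambda^+}*\mu_{\Lambda'}^{*n}$. Let
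\[ \Delta=\{\xi:\hat\tau(\xi)\geq1/2\},\qquad\Delta'=\{\xi:|\hat\mu_{\Lambda'}(\xi)|\geq1/3\}. \]
Call $\Theta\subset\Delta$ independent if no nontrivial combination of its elements with coefficients $0,\pm1$ lies in $\Delta'$. Suppose that some independent $\Theta$ has size $n$, and consider
\[ P(x)=\prod_{\xi\in\Theta}\bigl(1+\tfrac14\cos(2\pi\xi x/M)\bigr). \]
Since $\log(1+v)\geq v-v^2$ for $|v|\leq1/4$, we have $\E\log P(h)\geq n/16$.

On the other hand, $|\hat\beta|\leq3^{-n}$ outside $\Delta'$. Expanding the product, we get for every $z$
\[ \E_{x\in\Lambda}P(x-z)\leq2\sum_x\beta(x)P(x-z)\leq2\bigl(1+(5/4)^n3^{-n}\bigr)\leq4. \]
Thus the expectation of $P(h)$ given $\bb$ and $z$ is at most $4|\Lambda|/|X_\bb|$. A given $\bb\in(S+\Lambda)^m$ has probability $|X_\bb|/(|\Lambda||S|^m)$, so $\E P(h)\leq4e^{mt}$. Jensen's inequality now gives $n/16\leq mt+\log4$, which is false.

Hence a maximal independent set $\Theta$ has fewer than $n$ elements. By maximality, every $\xi\in\Delta$ is the sum of some $\xi'\in\Delta'$ and a combination of elements of $\Theta$ with coefficients $0,\pm1$. Let $\Lambda''=\Lambda'[\epsilon/60]$. For $x\in\Lambda''$ and $\xi'\in\Delta'$,
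\[ \tfrac13|1-e(\xi'x/M)|\leq\|\mu_{\Lambda'}-\mu_{\Lambda'+x}\|_1\leq\epsilon/30, \]
so $\|\xi'x/M\|\leq\epsilon/40$. The radius of $\Lambda''$ is $\gg\rho/(d^2n)$ and at most $\epsilon/(40n)$. To obtain $\Lambda^*$, add $\Theta$ to the frequencies of $\Lambda''$ and pass to a regular dilate by Lemma \ref{lem:size}.
\end{proof}

\section{A Local Dichotomy for Three-Term Progressions}\label{sec:dich}

In this section $\Lambda$ is a regular Bohr set of dimension $d$, and $A\subset\Lambda$ has relative density $\alpha>0$. We put $f=1_A/\alpha$ and
\[ R(y)=\frac1{|\Lambda|}\sum_xf(x)f(x+y). \]
Then $0\leq R\leq1/\alpha$ and $\hat R=|\hat f|^2/|\Lambda|$. We begin with the sifting lemma of Kelley and Meka.

\begin{lemma}[Sifting]\label{lem:sift}
Let $T\subset G$ be nonempty, let $p\geq600$ be an integer, and suppose that $\sigma=(\E_{b,b'\in T}R(b-b')^p)^{1/p}\geq1$. Then there is $T'\subset T$ with $|T'|\geq\alpha^p|T|/2$ and
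\[ \Prob_{b,b'\in T'}\bigl(R(b-b')\geq(1-\epsilon)\sigma\bigr)\geq1-\epsilon. \]
\end{lemma}

\begin{proof}
For $\bx\in G^p$ let $T_\bx=\{b\in T:x_i+b\in A\text{ for all }i\}$. A pair $b,b'\in T$ lies in $T_\bx$ for exactly $(\alpha|A|R(b-b'))^p$ values of $\bx$. Hence
\[ Q:=\sum_\bx|T_\bx|^2=(\alpha|A|\sigma)^p|T|^2, \]
and the pairs with $R(b-b')<(1-\epsilon)\sigma$ contribute at most $(1-\epsilon)^pQ$ to this count. Since $\sum_\bx|T_\bx|=|A|^p|T|$, the sets with $|T_\bx|<\alpha^p|T|/2$ contribute at most $Q/2$. In one of the remaining sets, the proportion of such pairs is at most $2(1-\epsilon)^p\leq\epsilon$.
\end{proof}

The following dichotomy is a variant of the one in \cite{raghavan}.

\begin{proposition}[Dichotomy, local version]\label{prop:dich}
Let $\Lambda_1=\Lambda[\epsilon/16]$ and $V=(2\cdot\Lambda_1)[1/2]$. Let $A_1\subset\Lambda_1$ have relative density $\alpha_1$. Suppose that $\alpha,\alpha_1\geq e^{-L}/2$, where $L\geq2$, and that $\|f*\mu_{\Lambda_1}\|_\infty\leq2$. Then one of the following holds:
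\begin{enumerate}
\item $\E_{y\in A_1}f*f(2y)\geq|\Lambda|/4$;
\item there are $\sigma\geq6/5$ and $T\subset V$ with $|T|\geq e^{-O(L^2)}|V|$ such that
\begin{equation}\label{eq:stable}
\Prob_{b,b'\in T}\bigl(R(b-b')\geq(1-\epsilon)\sigma\bigr)\geq1-\epsilon,\qquad\E_{b,b'\in T}R(b-b')\leq2\sigma.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Lambda_1=\kappa\Lambda$, so that $1600d\kappa\leq\epsilon$. Let $E=\Lambda\setminus(1-2\kappa)\Lambda$. Then $|E|\leq200d\kappa|\Lambda|$, and $E+\Lambda_1\subset(1+\kappa)\Lambda\setminus(1-3\kappa)\Lambda$. Hence
\[ \sum_{x\in E}f(x)\leq\sum_{x\in E+\Lambda_1}f*\mu_{\Lambda_1}(x)\leq800d\kappa|\Lambda|. \]
Put $\phi=f-1_\Lambda$, $w=\phi*\phi/|\Lambda|$ and $r(y)=\sum_x\phi(x)\phi(x+y)/|\Lambda|$. If $y$ lies in the dilate $(2\kappa)\Lambda$, then $\pm x\pm y\in\Lambda$ for all $x\in\Lambda\setminus E$. Expanding $\phi$, we get for such $y$
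\begin{equation}\label{eq:balanced}
\Bigl|w(y)+1-\frac{f*f(y)}{|\Lambda|}\Bigr|\leq\epsilon,\qquad|r(y)+1-R(y)|\leq\epsilon.
\end{equation}
This applies on $2\cdot\Lambda_1$, which contains $V-V$.

Suppose that (1) fails. Then $\E_{y\in A_1}w(2y)\leq-0.7$, so $\E_{y\in2\cdot\Lambda_1}w(y)^p\geq\alpha_1(0.7)^p$ for even $p$. Apply Lemma \ref{lem:narrow} to $2\cdot\Lambda_1$ with $\eta=1$ and $\nu=\mu_V*\mu_V$. For a suitable even $p$ with $150\leq p\ll L$, we find $z\in G$ such that
\[ \E_{b,b'\in V}w(z+b-b')^p\geq\tfrac12\alpha_1(0.7)^p\geq(0.6)^p. \]
Now $\hat r=|\hat w|$, and for every positive integer $j$,
\[ \E_{b,b'\in V}r(b-b')^j=\E_{\xi_1,\dots,\xi_j}\hat r(\xi_1)\cdots\hat r(\xi_j)\,|\hat\mu_V(\xi_1+\dots+\xi_j)|^2\geq0. \]
Comparing with the same expansion for $w(z+\cdot)$ shows that the $p$th of these moments is at least $(0.6)^p$. By the binomial theorem,
\[ \E_{b,b'\in V}(1+r(b-b'))^{4p}\geq\binom{4p}{p}(0.6)^p\geq(2.4)^p\geq(1.24)^{4p}. \]
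With \eqref{eq:balanced} this gives $\sigma_0:=(\E_{b,b'\in V}R(b-b')^{4p})^{1/(4p)}\geq6/5$.

Lemma \ref{lem:sift} yields $T_0\subset V$, of relative density $e^{-O(L^2)}$, such that $(T_0,\sigma_0)$ satisfies the first condition in \eqref{eq:stable}. If a pair $(T_j,\sigma_j)$ fails the second condition, apply Lemma \ref{lem:sift} to $T_j$ with exponent $600$. We obtain a pair $(T_{j+1},\sigma_{j+1})$ satisfying the first condition, with $\sigma_{j+1}>2\sigma_j$ and $|T_{j+1}|\geq e^{-O(L)}|T_j|$. Since $\sigma_j\leq1/\alpha$, the process stops after $O(L)$ steps, and we are in case (2).
\end{proof}

\section{Obtaining Density Increment in Two Stages}\label{sec:incr}

The first stage follows Raghavan's argument. What matters for us is that the set $T$ still detects the nonuniformity of $f$ after $f$ has been smoothed.

\begin{lemma}[Smoothing preserves energy]\label{lem:smooth}
Let $\Lambda$, $f$ and $R$ be as in Section \ref{sec:dich}, and let $V$ be a regular Bohr set of dimension $d$ and radius $\rho$. Suppose that $T\subset V$ has relative density at least $e^{-t}$, where $t\geq2$, and satisfies \eqref{eq:stable} with $\sigma\geq6/5$. Then there is a regular Bohr set $\Lambda^*\subset V$, of dimension $d+O(t^2)$ and radius at least $(dt)^{-O(1)}\rho$, such that $g=f*\mu_{\Lambda^*}$ satisfies
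\[ \|g*\mu_T\|_2^2\geq\tfrac98\|g\|_1. \]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:ap} to the Bohr set $V[1/16]$ and the set $S=T$, with $t+1$ in place of $t$ and $m=\lceil8\cdot10^6(t+1)\rceil$. In part (i), take $\ell=8$, $\nu=\mu_{-T}$ and $q=t+1$, and let $\psi$ be the indicator function of $\{R\geq(1-\epsilon)\sigma\}$. The hypotheses hold by Lemma \ref{lem:narrow}. We get $\langle\psi,\mu_{-T}*\mu_T*\tau^{*8}\rangle\geq1-2\epsilon$, and so
\[ \E_\xi\hat R(\xi)|\hat\mu_T(\xi)|^2\hat\tau(\xi)^8=\langle R,\mu_{-T}*\mu_T*\tau^{*8}\rangle\geq(1-3\epsilon)\sigma. \]
All terms on the left are nonnegative, and $\E_\xi\hat R|\hat\mu_T|^2\leq2\sigma$ by \eqref{eq:stable}. Thus the frequencies with $\hat\tau(\xi)<1/2$ contribute at most $2^{-7}\sigma\leq\epsilon\sigma$. At the other frequencies, $|\hat\mu_{\Lambda^*}(\xi)|^2\geq1-\epsilon$ by part (ii). Therefore
\[ \frac{\|g*\mu_T\|_2^2}{|\Lambda|}=\E_\xi\hat R|\hat\mu_T|^2|\hat\mu_{\Lambda^*}|^2\geq(1-5\epsilon)\sigma\geq\frac98. \]
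Finally, $\|g\|_1=|\Lambda|$.
\end{proof}

The second stage costs less when the function has a small supremum. It uses an asymmetric form of sifting, as in \cite{fhhk,beker}.

\begin{lemma}[Density increment for bounded functions]\label{lem:bounded}
Let $V$ be a regular Bohr set of dimension $d$ and radius $\rho$, and let $T\subset V$ have relative density at least $e^{-t}$. Let $g:G\to[0,e^\lambda]$ be nonzero, where $2\leq\lambda\leq t$. Suppose that
\[ |\supp g+V|\leq2\|g\|_1\qquad\text{and}\qquad\|g*\mu_T\|_2^2\geq\tfrac98\|g\|_1. \]
Then there is a regular Bohr set $\Lambda^{**}$, of dimension $d+O(\lambda^2t)$ and radius at least $(dt)^{-O(1)}\rho$, such that $\|g*\mu_{\Lambda^{**}}\|_\infty\geq1.045$.
\end{lemma}

\begin{proof}
Put $u=g*\mu_{-T}$, $U=\{u\geq1.1\}$ and $p=300$. Then $\|u\|_1=\|g\|_1$ and $\|u\|_2=\|g*\mu_T\|_2$. Jensen's inequality for the probability measure $u/\|g\|_1$ gives $\sum_yu(y)^p\geq(9/8)^{p-1}\|g\|_1$. Hence
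\begin{equation}\label{eq:tail}
\sum_{y\notin U}u(y)^p\leq(1.1)^{p-1}\|g\|_1\leq\frac\epsilon2\sum_yu(y)^p.
\end{equation}

Let $W=V[1]$, so that $|T-W|\leq2e^t|T|$. For $\bh\in G^p$ define
\[ g_\bh(v)=\prod_{i=1}^pg(v+h_i),\qquad W_\bh=\{w\in W:w+h_i\in T\text{ for all }i\}. \]
The substitution $b_i=w+h_i$ shows that for every function $F$,
\begin{equation}\label{eq:asym}
\sum_\bh\sum_v\sum_{w\in W_\bh}g_\bh(v)F(v-w)=|W||T|^p\sum_yF(y)u(y)^p.
\end{equation}
In particular $Q:=\sum_\bh\|g_\bh\|_1|W_\bh|\geq|W||T|^p\|g\|_1$.

Since $\sum_\bh|W_\bh|=|W||T|^p$, the terms with $\|g_\bh\|_1<\|g\|_1/4$ contribute at most $Q/4$. Also $\|g_\bh\|_1\leq e^{p\lambda}\|g\|_1$, and $W_\bh$ is empty unless $\bh\in(T-W)^p$. So the terms with $|W_\bh|<\frac14(2e^{t+\lambda})^{-p}|W|$ contribute at most $Q/4$ as well. Take $F=1_{G\setminus U}$ in \eqref{eq:asym} and use \eqref{eq:tail}. Among the remaining $\bh$ there is one for which $\nu=g_\bh/\|g_\bh\|_1$ and $S=-W_\bh\subset W$ satisfy
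\[ \langle1_U,\nu*\mu_S\rangle\geq1-\epsilon,\qquad\|\nu\|_\infty\leq\frac{4e^{p\lambda}}{\|g\|_1},\qquad|S|\geq e^{-O(t)}|W|. \]

As $|U|\leq\|g\|_1$, we have $\|1_U\|_2\|\nu\|_2\leq2e^{p\lambda/2}$. Choose a positive integer $\ell=O(\lambda)$ with $2^{-\ell}\|1_U\|_2\|\nu\|_2\leq\epsilon$. Put $q=p\lambda+3$ and $m=\lceil10^6q\ell\rceil=O(\lambda^2)$. Apply Proposition \ref{prop:ap} to the Bohr set $W[1/(2\ell)]$ and the set $S$, with $O(t)$ in place of $t$. This gives a measure $\tau$ and a Bohr set $\Lambda^{**}$ of the required dimension and radius.

The support of $\tau^{*\ell}$ lies in $V$, and that of $\nu$ lies in a translate of $\supp g$. Hence part (i) applies with this $q$. The function
\[ \Phi(x)=\sum_y1_U(x+y)\,(\nu*\mu_S*\tau^{*\ell})(y) \]
therefore takes values in $[0,1]$ and has $\Phi(0)\geq1-2\epsilon$.

Write $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is the part of the Fourier expansion on which $\hat\tau(\xi)\geq1/2$. By Cauchy--Schwarz and Parseval,
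\[ \|\Phi_2\|_\infty\leq2^{-\ell}\|1_U\|_2\|\nu\|_2\leq\epsilon, \]
so $\|\Phi_1\|_\infty\leq2$. Fix $x\in\Lambda^{**}$. By part (ii), there is a finite sum $P(v)=\sum_\theta c_\theta e(\theta v)$, with real frequencies $|\theta|\leq\epsilon/20$, such that $P(j)=\Phi_1(jx)$ for all $j\in\Z$. Bernstein's inequality \cite[Chapter 11]{boas} states that
\[ \sup_\R|P'|\leq2\pi\frac{\epsilon}{20}\sup_\R|P|. \]
Since also $\sup_\R|P|\leq2+\frac12\sup_\R|P'|$, we obtain $\sup_\R|P'|\leq\epsilon$. Thus $|\Phi_1(x)-\Phi_1(0)|\leq\epsilon$, and $\Phi(x)\geq1-5\epsilon$.

Averaging over $x\in\Lambda^{**}$ shows that $\|1_U*\mu_{\Lambda^{**}}\|_\infty\geq1-5\epsilon$. Since $u\geq1.1\cdot1_U$, we conclude that
\[ \|g*\mu_{\Lambda^{**}}\|_\infty\geq\|u*\mu_{\Lambda^{**}}\|_\infty\geq1.1(1-5\epsilon)=1.045.\qedhere \]
\end{proof}

For $A\subset G$, let $D_A(\Lambda)=\|1_A*\mu_\Lambda\|_\infty$ be the largest density of $A$ on a translate of $\Lambda$. For $n\in G$, put $A(n)=A\cap(A+n)\cap(A-n)$.

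\begin{proposition}[Iterative step]\label{prop:step}
Let $\Lambda_0$ be a regular Bohr set of dimension $d$ and radius $\rho$. Let $A\subset G$ and $\delta=D_A(\Lambda_0)\geq e^{-L}$, where $L\geq2$. Then there is a regular Bohr set $\Lambda'$, of radius at least $(dL)^{-O(1)}\rho$, for which one of the following holds:
\begin{enumerate}
\item $\Lambda'$ has dimension $d$, and for every $Z\subset G$ with $|Z|\leq\delta^3|\Lambda'|/20$ there is $n\notin Z$ with $D_{A(n)}(\Lambda')\geq\delta^3/8$;
\item $\Lambda'$ has dimension $d+O(L^{10/3})$, and $D_A(\Lambda')\geq(1+\epsilon)\delta$;
\item $\Lambda'$ has dimension $d+O(L^4)$, and $D_A(\Lambda')\geq\exp(L^{2/3})\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Lambda=\Lambda_0[\epsilon]$ and $\Lambda_1=\Lambda[\epsilon/16]$. We may assume that $D_A(\Lambda)$ and $D_A(\Lambda_1)$ are at most $(1+\epsilon)\delta$, since otherwise (2) holds. By Lemma \ref{lem:narrow},
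\[ 2\mu_{\Lambda_0}\leq(1+\epsilon)\,\mu_{\Lambda_0^+}*(\mu_\Lambda+\mu_{\Lambda_1}). \]
So $1_A*\mu_\Lambda+1_A*\mu_{\Lambda_1}\geq2(1-\epsilon)\delta$ at some point, and after translating $A$ we may take that point to be $0$. The relative densities $\alpha$ of $A\cap\Lambda$ and $\alpha_1$ of $A_1=A\cap\Lambda_1$ are then both at least $0.97\delta$. The function $f=1_{A\cap\Lambda}/\alpha$ satisfies
\begin{equation}\label{eq:compare}
\|f*\mu_{\Lambda'}\|_\infty\leq\frac{D_A(\Lambda')}{0.97\delta}
\end{equation}
for every Bohr set $\Lambda'$. In particular, Proposition \ref{prop:dich} applies.

In its first case, there are at least $\alpha^2\alpha_1|\Lambda||\Lambda_1|/4\geq\delta^3|\Lambda||\Lambda_1|/5$ pairs $(y,n)$ with $n\in\Lambda+\Lambda_1$ and $y\in\Lambda_1\cap A(n)$. If $|Z|\leq\delta^3|\Lambda_1|/20$, then at most $\delta^3|\Lambda||\Lambda_1|/20$ of these pairs have $n\in Z$. Since $|\Lambda+\Lambda_1|\leq(1+\epsilon)|\Lambda|$, some $n\notin Z$ has $|\Lambda_1\cap A(n)|\geq\delta^3|\Lambda_1|/8$. This is (1), with $\Lambda'=\Lambda_1$.

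In its second case we obtain $T\subset V$ of relative density at least $e^{-t}$, where $t=CL^2$. Lemma \ref{lem:smooth} gives $\Lambda^*\subset V$ of dimension $d+O(L^4)$. If $D_A(\Lambda^*)\geq\exp(L^{2/3})\delta$, then (3) holds.

Otherwise \eqref{eq:compare} shows that $g=f*\mu_{\Lambda^*}$ is bounded by $e^\lambda$, where $\lambda=L^{2/3}+1$. Moreover
\[ |\supp g+V|\leq|\Lambda+\Lambda_1+\Lambda_1|\leq2|\Lambda|=2\|g\|_1. \]
We apply Lemma \ref{lem:bounded} with the same $T$ and $V$. Since $V$ has dimension $d$, the resulting Bohr set $\Lambda^{**}$ has dimension $d+O(L^{10/3})$. As $g$ is an average of translates of $f$,
\[ \|f*\mu_{\Lambda^{**}}\|_\infty\geq\|g*\mu_{\Lambda^{**}}\|_\infty\geq1.045. \]
By \eqref{eq:compare}, $D_A(\Lambda^{**})\geq1.045\cdot0.97\delta\geq(1+\epsilon)\delta$, which is (2).
\end{proof}

\begin{corollary}[Roth's theorem, local version]\label{cor:local}
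Let $\Lambda$ be a regular Bohr set of dimension $d$ and radius $\rho$, and let $D_A(\Lambda)\geq e^{-L}$, where $L\geq2$. There is a regular Bohr set $\Lambda'$, of dimension $d+O(L^{13/3})$ and radius at least $(dL)^{-O(L)}\rho$, with the following property. For every $Z\subset G$ with $|Z|\leq e^{-3L}|\Lambda'|/20$, there is $n\notin Z$ with $D_{A(n)}(\Lambda')\geq e^{-3L}/8$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:step} repeatedly, with the same $A$ and $L$, until case (1) occurs. Densities never exceed $1$, so case (2) occurs $O(L)$ times and case (3) occurs at most $L^{1/3}$ times. The total increase in dimension is
\[ O(L\cdot L^{10/3}+L^{1/3}\cdot L^4)=O(L^{13/3}). \]
Each of the $O(L)$ steps therefore shrinks the radius by a factor of at most $(dL)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $H=s^{\log_23}\log(2/\delta)$, and note that $H\geq2$. The hypothesis says that $H\leq c(\log N/\log\log N)^{3/16}$. If $c$ is small enough, this implies
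\begin{equation}\label{eq:large}
\log N\geq CH^{16/3}\log H
\end{equation}
with $C$ as large as we wish. From now on we use only \eqref{eq:large}.

Regard $A$ as a subset of $G=\Z/M\Z$ with $M=2N+1$. Set
\[ k=\lceil\log_2s\rceil,\qquad L_0=1+\log(3/\delta),\qquad L_{j+1}=3L_j+3. \]
Then $3^k\ll H$ and $L_0+\dots+L_k\ll H$. Start with $A_0=A$ and the regular Bohr set $\Lambda_0=\Lambda_{\{0\},1}=G$.

Suppose that $j<k$, and that $n_1,\dots,n_j$, $A_j$ and $\Lambda_j$ have been chosen with $D_{A_j}(\Lambda_j)\geq e^{-L_j}$. Let $\Lambda_{j+1}$ be the Bohr set given by Corollary \ref{cor:local}. Summing the costs of the steps so far, we see that it has dimension $O(H^{13/3})$ and radius at least $H^{-O(H)}$. By Lemma \ref{lem:size} and \eqref{eq:large},
\[ |\Lambda_{j+1}|\geq M\exp(-O(H^{16/3}\log H))\geq20\cdot3^je^{3L_j}. \]
We may therefore choose $n_{j+1}$ outside the set
\[ Z_j=\{\omega_1n_1+\dots+\omega_jn_j:\omega_i\in\{-1,0,1\}\} \]
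so that $A_{j+1}=A_j(n_{j+1})$ has $D_{A_{j+1}}(\Lambda_{j+1})\geq e^{-L_{j+1}}$. Here $Z_0=\{0\}$.

After $k$ steps, pick $y\in A_k$. The points $x_\omega=y+\sum_i\omega_in_i$ lie in $A$ for all $\omega\in\{-1,0,1\}^k$. The $2^k\geq s$ points with $\omega\in\{-1,1\}^k$ are distinct, because $M$ is odd and $n_{j+1}\notin Z_j$ for each $j$. Any two of them satisfy
\[ x_\omega+x_{\omega'}=2x_{(\omega+\omega')/2} \]
in $G$. Since $M>2N$, the same equation holds for their representatives in $[N]$. Any $s$ of these points thus generate a nontrivial $s$-configuration in $A$.
\end{proof}

\section{Proof of Corollary \ref{cor:sumfree}}\label{sec:sumfree}

We quote the reduction of Sudakov, Szemer\'edi and Vu \cite{ssv}, in the form given by Shao \cite[Section 6]{shao}. That argument calls on a density theorem at one point only, for a set of density $\gg h^{-362}$ in an interval of length $\gg n^{1/2}$. It proves the following.

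\begin{proposition}[Sudakov--Szemer\'edi--Vu, Shao]\label{prop:reduction}
There is an absolute constant $C_1$ such that the following holds for all sufficiently large integers $h$ and $n$ with $h\leq\log n$. Suppose that, for every $N\geq n^{1/3}$, every subset of $[N]$ of density at least $h^{-C_1}$ contains a nontrivial $h$-configuration. Then every set $A$ of $n$ integers has a subset $B$ with $|B|\gg h\log n/\log h$ such that $b+b'\notin A$ for all distinct $b,b'\in B$.
\end{proposition}

\begin{proof}[Proof of Corollary \ref{cor:sumfree}]
Fix $\gamma'$ with $\gamma<\gamma'<3/(16\log_23)$, and put $h=\lfloor(\log n)^{\gamma'}\rfloor$. Since $\gamma'\log_23<3/16$, for large $n$ and all $N\geq n^{1/3}$ we have
\[ h^{\log_23}\log(2h^{C_1})\leq c\,(\log N/\log\log N)^{3/16}. \]
Theorem \ref{thm:main} then verifies the hypothesis of Proposition \ref{prop:reduction}. The resulting set $B$ has size $\gg(\log n)^{1+\gamma'}/\log\log n$, which exceeds $(\log n)^{1+\gamma}$ for large $n$.
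\end{proof}

\end{document}
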